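# Logarithmic decay of eigenfunction averages over arbitrary submanifolds of Anosov manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a closed manifold with Anosov geodesic flow, averages of Laplace eigenfunctions over every closed submanifold improve on the universal bound by a factor $(\log h^{-1})^{-1/2}$. No assumption is made on the dimension, the curvature, the submanifold or the defect measure. This proves a conjecture of Canzani and Galkowski. The main step is an exponential bound for the returns of a Legendrian submanifold to itself.

## 1. Introduction

Let $M$ be a smooth closed connected Riemannian manifold of dimension $n\ge2$, and $H\subset M$ a smooth closed embedded submanifold of codimension $k\geq1$. Put $P=-h^2\Delta-1$, and let $P\phi_h=0$, $\|\phi_h\|_{L^2}=1$. Zelditch [Z] proved that
$$\int_H\phi_h\,d\sigma_H=O(h^{(1-k)/2}).$$

### Previous results

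Canzani, Galkowski and Toth [CGT] showed that, for a hypersurface, the averages of $\phi_h$ and $h\partial_{\mathbf n}\phi_h$ are $o(1)$ if the defect measure $\mu$ is conormally diffuse. This means that the induced measure
$$\mu_H(A)=\frac1{2t_0}\,\mu\Big(\bigcup_{|t|\le t_0}\varphi_tA\Big)$$
vanishes on the unit conormal bundle $SN^*H$. Here $\varphi_t$ is the geodesic flow and $t_0$ is small.

Canzani and Galkowski [CG1] obtained $o(h^{(1-k)/2})$ whenever $\mu_H$ is singular with respect to volume on $SN^*H$. They deduced this bound for all $H$ on Anosov surfaces and in constant negative curvature. Wyman and Xi [WX] obtained it when the return map on $SN^*H$ has no nonzero invariant $L^1$ measure.

Logarithmic gains were proved by Sogge, Xi and Zhang [SXZ] and by Wyman [W]. The most general results are in [CG2, CG3]. For Anosov flows they cover:

- surfaces, and submanifolds with $k>(n+1)/2$;
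- geodesic spheres and pieces of horospheres;
- nonpositive curvature, if $k>1$ or $H$ is totally geodesic;
- any $H$ for which no tangent space of $SN^*H$ is the sum of a nonzero stable and a nonzero unstable subspace.

After Theorem 4 of [CG3], the authors conjecture that estimate (1) below holds for every $H$ whenever the flow is Anosov. To my knowledge, for general hypersurfaces in dimension $n\ge3$, this was open even in constant curvature. In variable negative curvature even the bound $o(1)$ was open.

### New results

Write $H_h^s$ for the semiclassical Sobolev spaces.

**Theorem 1.** *Suppose the geodesic flow of $M$ is Anosov, and let $H$ be any smooth closed embedded submanifold of codimension $k$. There is $C$ such that for every $w\in C^\infty(H)$, all $h<h_0(w)$ and all $u\in C^\infty(M)$,*
$$\Big|\int_H wu\,d\sigma_H\Big|\le Ch^{\frac{1-k}2}\|w\|_\infty\Big(\frac{\|u\|_{L^2}}{\sqrt{\log h^{-1}}}+\frac{\sqrt{\log h^{-1}}}{h}\|Pu\|_{H_h^{(k-3)/2}}\Big).\tag{1}$$
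*If $H$ is a hypersurface with unit normal $\mathbf n$, then all normalized eigenfunctions satisfy*
$$\Big|\int_H w\phi_h\,d\sigma_H\Big|+\Big|\int_H w\,h\partial_{\mathbf n}\phi_h\,d\sigma_H\Big|=O\big((\log h^{-1})^{-1/2}\big).\tag{2}$$

Thus, on Anosov manifolds, the hypothesis of the main theorem of [CGT] can be dropped and its conclusion holds with a rate.

Estimate (1) is attained by quasimodes for every such pair $(M,H)$. Indeed, by the sum formula of [Z], the squared averages of an orthonormal eigenbasis with frequencies in $[N,2N]$ sum to at least $cN^k$. Some window of width $1/\log N$ therefore carries at least $cN^{k-1}/\log N$.

Put $d=n-1$ and $X=S^*M$, with contact form $\alpha$. A $d$-dimensional submanifold of $X$ is *Legendrian* if $\alpha$ vanishes on it. An example is $SN^*H$. Theorem 1 follows from the geodesic beam estimate of [CG2] and the next result.

**Theorem 2.** *Suppose the geodesic flow is Anosov and $L\subset X$ is a smooth Legendrian submanifold. Every point of $L$ has a neighbourhood $U\subset L$ and constants $K,c,C>0$ with the following property. For each integer $m\ge0$ there is a Borel set $Z_m\subset U$, covered by at most $Ce^{-cm}e^{dKm}$ balls of radius $e^{-Km}$, such that*
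$$\operatorname{dist}(\varphi_tx,y)>e^{-Km}\qquad\text{for all }x,y\in U\setminus Z_m,\quad t\in[m,m+1].$$

**Corollary 3.** *In the setting of Theorem 1 there is a set $Z\subset SN^*H$ of Hausdorff dimension less than $n-1$ such that $\mu_H(SN^*H\setminus Z)=0$ for every flow-invariant probability measure $\mu$.*

In [CG1] it is also conjectured that the topologically recurrent subset of $SN^*H$ has volume zero. We do not prove that statement. Theorem 1 implies the eigenfunction bound which it was intended to give.

### Method

If Theorem 2 fails, then $\varphi_tL$ is almost tangent to $L$, to high order, on a set of subexponentially small measure (§3). The Legendrian condition forces the intermediate images of $L$ to have uniformly bounded geometry at most times (§§4–5). In the limit we get a compact family of jets along which stable and unstable directions are jointly integrable. The geometry of the universal cover rules this out (§2).

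Several devices are adapted from other work. Control of iterated discs at most times is in the spirit of Yomdin [Y] and Ben Ovadia–Burguet [BB]. We use Christ's nested cubes [C] and an entropy argument like that of Hochman–Shmerkin [HS]. Following jets along unstable leaves was suggested by the templates of Tsujii–Zhang [TZ]. Section 2 is a coarse form of the classical relation between temporal distance and the boundary cross-ratio. We prove the versions that we need.

### Conventions

Write $TX=E^{\rm u}\oplus E^{\rm s}\oplus E^0$ for the Anosov splitting and $W^{\rm u},W^{\rm s}$ for the strong leaves. Fix $0<\lambda\le\Lambda$ such that, for $t\ge0$,
$$\|d\varphi_t|_{E^{\rm s}}\|+\|d\varphi_{-t}|_{E^{\rm u}}\|\le Ce^{-\lambda t},\qquad \|d\varphi_{\pm t}\|\le Ce^{\Lambda t}.$$
The form $\omega=d\alpha$ is symplectic on $\ker\alpha=E^{\rm u}\oplus E^{\rm s}$ and vanishes on each summand.

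The *$\ell$-jet* of a $d$-dimensional submanifold at $z$ consists of its tangent plane $V\subset T_zX$ and the degree $\ell$ Taylor polynomial of its graph function $V\to V^\perp$, in normal coordinates at $z$. Jets with bounded coefficients form a relatively compact set. The flow acts continuously on jets.

## 2. A global obstruction

We use two classical facts.

- An Anosov metric has no conjugate points, and $E^{\rm s}\oplus E^0$ and $E^{\rm u}\oplus E^0$ are transverse to the fibres of $\pi:X\to M$ [K, M]. In particular, geodesics in the universal cover $\tilde M$ minimize length.
- The universal cover of a closed manifold with no conjugate points and expansive geodesic flow is Gromov hyperbolic [R]. Anosov flows are expansive.

Write $|a,b|$ for distance in $\tilde M$ and $(a|b)_o=\frac12(|a,o|+|b,o|-|a,b|)$. Hyperbolicity says that $(a|b)_o\ge\min\{(a|c)_o,(c|b)_o\}-\delta_0$ for a fixed $\delta_0$. Equivalently,
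$$|a,b|+|c,o|\le\max\{|a,c|+|b,o|,\ |a,o|+|b,c|\}+2\delta_0.\tag{3}$$
In this section points and paths are lifted to $S^*\tilde M$.

For distinct $z,z'$ on one stable leaf, a *separation time* is a number $\sigma$ such that $\varphi_{-\sigma}z$ and $\varphi_{-\sigma}z'$ have leafwise distance $1$.

**Lemma 4.** *If $\sigma$ is a separation time, then uniformly in $z,z'$ and $t\in\mathbb R$,*
$$|\pi\varphi_{-t}z,\pi\varphi_{-t}z'|=2(t-\sigma)_++O(1).$$
*The time-reversed statement holds on unstable leaves.*

*Proof.* We may take $\sigma=0$. The upper bound is clear.

Give $\mathbb R\times W^{\rm s}(z)$ the complete metric induced by $(t,v)\mapsto\varphi_tv$. By transversality, $(t,v)\mapsto\pi\varphi_tv$ is a local diffeomorphism to $\tilde M$ whose differential and inverse differential are bounded. It is therefore a covering, hence a diffeomorphism. Lifting a minimizing segment and projecting it to $W^{\rm s}(z)$ shows that leafwise distance is bounded by a uniform function of the distance between base points.

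Consequently there is a uniform $t_1$ such that $a=\pi\varphi_{-t_1}z$ and $a'=\pi\varphi_{-t_1}z'$ satisfy $|a,a'|>4\delta_0+1$. For $t\ge t_1$, let $b,b'$ be the corresponding points at time $-t$. Take $o=\pi\varphi_\tau z$ with $\tau\to\infty$. Up to errors tending to zero,
$$(a|b)_o=(a'|b')_o=\tau+t_1,\quad (a|a')_o=\tau+t_1-\tfrac12|a,a'|,\quad (b|b')_o=\tau+t-\tfrac12|b,b'|.$$
The inequality $(a|a')_o\ge\min\{(a|b)_o,(b|b')_o,(b'|a')_o\}-2\delta_0$ forces $(b|b')_o\le\tau+t_1$. Hence $|b,b'|\ge2(t-t_1)$. ∎

Let $\mathcal K$ be a set of $\ell$-jets. A *$\mathcal K$-disc at $J\in\mathcal K$* is a disc centred at the base point of $J$, together with a smooth $d$-manifold containing it. We require the jets of this manifold at all points of the disc to lie in $\mathcal K$, and the jet at the centre to be $J$.

**Proposition 5.** *Let $p,q\ge1$ with $p+q=d$, and let $\ell$ be large in terms of $\Lambda/\lambda$. There is no nonempty compact flow-invariant set $\mathcal K$ of $\ell$-jets with the following property: at every $J\in\mathcal K$, based at $z$, there are $\mathcal K$-discs $A_J\subset W^{\rm u}(z)$ and $B_J\subset W^{\rm s}(z)$ of dimensions $p$ and $q$, which are graphs of uniform size with uniform $C^2$ bounds.*

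*Proof.* Suppose $\mathcal K$ exists. A *$\mathcal K$-path* is a continuous path in $\mathcal K$ given piecewise by the jets of a smooth $d$-manifold along a curve in that manifold. Its length is the length of the base curve. The flow preserves $\mathcal K$-paths. We first note:

> (∗) A $\mathcal K$-path of small length $\epsilon$ starting at $J$ ends within $C\epsilon^\ell$ of the graph of the Taylor polynomial of $J$.

Indeed, the tangent planes turn at bounded speed, so the jets remain graphs over the plane of $J$. Let $v$ be the position in that plane and $c_i$ the $i$th derivative of the graph. Then $\dot c_i=c_{i+1}\dot v$ for $i<\ell$, and $c_\ell$ is bounded. Subtract the same identities for the Taylor polynomial and integrate $\ell$ times.

Set $\theta=2+2\Lambda/\lambda$ and assume $(\ell-1)\lambda>2\Lambda(\theta+2)$. For large $\sigma$ put
$$\epsilon=e^{-\lambda\sigma/2},\qquad T_0=\theta\sigma.$$
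Apply $\varphi_{2\sigma}$ to a radius of some $A_J$. This gives a $\mathcal K$-path in an unstable leaf, of length at most $Ce^{2\Lambda\sigma}$. Divide it into $N\le Ce^{2\Lambda\sigma}/\epsilon$ arcs of length at most $\epsilon$, with endpoints $z_0,\dots,z_N$ and jets $J_0,\dots,J_N$. By Lemma 4,
$$|\pi z_0,\pi z_N|=4\sigma+O(1).\tag{4}$$
All the points $\varphi_{-T_0}z_i$ are within $o(1)$ of each other as $\sigma\to\infty$.

We construct points $z_i'\in B_{J_i}$ within $\epsilon$ of $z_i$. By continuity, we can choose $z_0'$ with separation time $\sigma$ from $z_0$. Its distance from $z_0$ is at most $Ce^{-\lambda\sigma}\le\epsilon$.

Given $z_i'$, let $J_i'$ be the jet that $B_{J_i}$ carries there. The plane of any $J\in\mathcal K$ is $TA_J\oplus TB_J$. The summands are its projections to $E^{\rm u}$ and $E^{\rm s}$, so they are uniformly transverse and depend continuously on that plane. The projections of $A_{J_i'}$ and $B_{J_{i+1}}$ to the plane of $J_i$ therefore meet within $C\epsilon$ of the origin.

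Let $v\in A_{J_i'}$ and $z_{i+1}'\in B_{J_{i+1}}$ lie over the intersection. Both are reached from $J_i$ by $\mathcal K$-paths of length $O(\epsilon)$. By (∗), $\operatorname{dist}(v,z_{i+1}')\le C\epsilon^\ell$. Hence
$$\operatorname{dist}(\varphi_{-T_0}z_i',\varphi_{-T_0}z_{i+1}')\le C\epsilon e^{-\lambda T_0}+C\epsilon^\ell e^{\Lambda T_0}.$$
By the choice of $\theta$ and $\ell$, the sum of $N$ such errors is $o(1)$. It follows that
$$|\pi\varphi_{-T_0}z_{i+1},\pi\varphi_{-T_0}z_{i+1}'|=2(T_0-\sigma)+O(1),$$
uniformly in $i$. By Lemma 4, the pair $z_{i+1},z_{i+1}'$ has separation time $\sigma+O(1)$. Its distance is thus at most $Ce^{-\lambda\sigma}\le\epsilon$, and the induction continues.

Finally put $a=\pi\varphi_{-T_0}z_0$ and $b=\pi\varphi_{-T_0}z_0'$. Each is within $T_0+1$ of both $\pi z_0$ and $\pi z_N$. On the other hand, Lemma 4 and (4) give
$$|a,b|+|\pi z_0,\pi z_N|=2T_0+2\sigma+O(1).$$
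This contradicts (3) for large $\sigma$. ∎

## 3. From many returns to many tangencies

We begin the proof of Theorem 2. At the given point of $L$, split $TL$ into $TL\cap E^{\rm s}$, of dimension $q$, and a complement, of dimension $p=d-q$. Choose small coordinate boxes
$$U=[-1,1]^p\times[-1,1]^q\subset U^+=[-2,2]^p\times[-2,2]^q$$
in $L$ adapted to this splitting. We arrange that:

- the *horizontal* $p$-discs make an angle bounded below with $E^{\rm s}\oplus E^0$;
- the *vertical* $q$-discs make an angle bounded below with $E^{\rm u}\oplus E^0$;
- $(\tau,x)\mapsto\varphi_\tau x$ embeds $[-4\tau_0,4\tau_0]\times U^+$ for some $\tau_0\in(0,1)$.

Fix $t_*$ so large that $f=\varphi_{t_*}$ satisfies
$$|df^{s+1}v|\ge100\,|df^sv|\qquad(s\ge0,\ v\text{ horizontal or unstable}),\tag{5}$$
and $f^{-1}$ satisfies the same bound on vertical and stable vectors. Put $\Gamma=\sup\|df^{\pm1}\|$. Fix $\ell\ge2$ large enough for Proposition 5 and such that $50^\ell>\Gamma$.

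Given $K$ and an integer $T$, divide $U$ into cubes of side $\eta=1/\lceil e^{KT}\rceil$. Form a bipartite graph on two copies of the set of cubes. Join $Q$ to $Q'$ if there is a *witness*
$$(x,y,t)\in Q\times Q'\times[T,T+1],\qquad\operatorname{dist}(\varphi_tx,y)\le e^{-KT}.$$
The vertices of a maximal matching meet every edge, so the union of their cubes has the separation property required of $Z_T$. For boundedly many $T$ we may take $Z_T=U$.

**Assume Theorem 2 fails for $U$.** Then for each $j$, with $K=j$, there are $T=T_j\ge j$ and a matching with at least $e^{-T/j}\eta^{-d}$ edges. From now on we let $j\to\infty$, passing to subsequences when needed. A quantity is *negligible* if it is $O(e^{-NT})$ for every fixed $N$. Thus $\eta$ is negligible, whereas each fixed derivative of $\varphi_t$, $|t|\le4T$, is $O(e^{CT})$.

Fix one witness for each matched edge. After keeping a fixed fraction of the edges and changing $T$ by at most one, all witnesses have $|t-T|\le\tau_0$.

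**The cases $q=0$ and $p=0$.** Consider two witnesses whose $x$'s, or whose $y$'s, are within $e^{\lambda T}\eta$. By the embedding property, all three coordinate differences $\dot x,\dot y,\dot t$ are $O(e^{CT}\eta)$. Since $e^{CT}\eta^2=o(\eta)$, Taylor's formula gives
$$\dot y=d\varphi_t\dot x+O(\eta)\pmod{E^0}.$$
If $q=0$, the unstable component gives $e^{\lambda T}|\dot x|\le C(|\dot y|+\eta)$. A set of diameter $e^{\lambda T}\eta$ then contains only $O(1)$ of the $y$'s. If $p=0$, the stable component gives $|\dot y|\le C(e^{-\lambda T}|\dot x|+\eta)$, and the same holds for the $x$'s. In either case there are at most $Ce^{-d\lambda T}\eta^{-d}$ edges, a contradiction.

Hence $p,q\ge1$.

**Lemma 6.** *There are probability measures $\nu=\nu_j$ on $U\times U\times[T-1,T+1]$ such that:*

*(a) the laws of $x$ and of $y$ have densities at most $e^{o(T)}$;*

*(b) uniformly for $(x,y,t)\in\operatorname{supp}\nu$ and $|\sigma|\le2T$, the $\ell$-jet of $\varphi_\sigma L$ at $\varphi_\sigma x$ differs negligibly from that of $\varphi_{\sigma-t}L$ at $\varphi_{\sigma-t}y$.*

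*Proof.* Choose a matched edge $(Q,Q')$ uniformly. Then choose $x\in Q$ and $y\in Q'$ uniformly, and let $t$ be the witness time. Property (a) holds, and $\operatorname{dist}(\varphi_tx,y)$ is negligible.

Near the flow-out of $U^+$ take coordinates $(v,\tau,\chi)$ in which $(v,\tau,0)=\varphi_\tau v$. Extend $\chi$ smoothly to $X$ and put $F=\chi\circ\varphi_T|_U$. At the chosen points $x$ we have $|F(x)|\le\epsilon_0$, with $\epsilon_0$ negligible.

Suppose a real function $\psi$ on $[-1,1]$ satisfies $|\psi''|\le B$, with $B\ge1$. Then for $0<\epsilon<1$,
$$\big|\{|\psi|\le\epsilon,\ |\psi'|>\epsilon^{1/3}\}\big|\le CB\epsilon^{1/3}.$$
Indeed, on an interval of length $\epsilon^{1/3}/(2B)$ meeting this set we have $|\psi'|\ge\epsilon^{1/3}/2$, so the interval contributes at most $4\epsilon^{2/3}$.

Apply this on coordinate lines to the partial derivatives of $F$ of order $i$, with $\epsilon=\epsilon_0^{3^{-i}}$, for $0\le i\le\ell$. Outside a set of negligible measure, $|F(x)|\le\epsilon_0$ implies that all derivatives of $F$ at $x$ through order $\ell+1$ are negligible. Condition on avoiding this set. This preserves (a).

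On $\{\chi=0\}$ the form $\alpha$ restricts to $d\tau$. So $\alpha-d\tau$ is a smooth combination of the components of $\chi$ and $d\chi$. Since $\varphi_TL$ is Legendrian, the derivatives of $\tau\circ\varphi_T|_U$ of orders $1,\dots,\ell$ are also negligible at $x$. This proves (b) for $\sigma=T$. Applying $\varphi_{\sigma-T}$ costs only a factor $e^{CT}$. ∎

Put $S=\lfloor T/t_*\rfloor$. A *sample* is $(x,y,t,s)$, where $(x,y,t)$ has law $\nu$ and $s$ is independent and uniform in $\{0,\dots,S\}$. An event is *typical* if its probability tends to $1$ as $j\to\infty$.

## 4. A regularity scale

### Flags

A *flag* is a germ $(A,\Sigma)$ of submanifolds $A\subset\Sigma$, of dimensions $p$ and $d$, in a Euclidean space. In orthogonal coordinates adapted to $TA\subset T\Sigma$ it has a unique *normal parametrization*
$$\Phi(a,b)=\big(a,\ b+G_1(a),\ G_2(a,b)\big),\qquad a\in\mathbb R^p,\ b\in\mathbb R^q.$$
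Here $\Phi(\cdot,0)$ parametrizes $A$, and $G_1,G_2$ vanish to second order at $0$.

For $i\ge2$, let $N_i$ be the supremum of $|D^i\Phi(0)(v_1,\dots,v_i)|$ over unit vectors in $T\Sigma$, at most $\ell$ of which lie outside $TA$. These numbers depend only on $\Phi$ modulo $O(|b|^{\ell+1})$, that is, on the $\ell$-jets of $\Sigma$ along $A$. We discard the higher terms in $b$ whenever we estimate $\Phi$ or take limits of flags. Dilation by $1/\rho$ multiplies $N_i$ by $\rho^{i-1}$.

For $x\in U^+$, let $D$ be its horizontal disc. Write $N_i(s)=N_i(s,x)$ for the numbers associated with $(f^sD,f^sL)$ in normal coordinates at $f^sx$.

Suppose that $0<\rho\le1$ and $\rho^{m-1}N_m(s)\le B$ for $2\le m<i$. We claim that
$$\rho^{i-1}N_i(s+1)\le C_0\,100^{-i}\rho^{i-1}N_i(s)+C(i,B),\qquad C_0=2\Gamma(100\Gamma)^\ell.\tag{6}$$
After dilation, $f$ becomes a map $F$ with uniformly bounded derivatives. The new normal parametrization is $F\circ\Phi\circ\Psi$, where $\Psi$ preserves $\{b=0\}$ and $d\Psi(0)=(dF|_{T\Sigma})^{-1}$. The terms not involving $D^i\Phi$ are bounded by $C(i,B)$.

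The remaining term comes from the homogeneous expression $\zeta=dF\circ D^i\Phi\circ(d\Psi)^{\otimes i}$. Restoring normal form replaces its components $(\zeta_1,\zeta_2,\zeta_3)$ by $(0,\zeta_2(a,0),\zeta_3(a,b))$, at a cost of at most a factor $2$. By (5), $d\Psi$ contracts each argument tangent to the new disc by a factor $100$. It expands each of the at most $\ell$ other arguments by at most $\Gamma$. This proves (6).

Fix $\ell_1\ge\ell$ with $C_050^{-\ell_1}\le\frac12$. For any flag put
$$\kappa=\max_{2\le i\le\ell_1}N_i^{1/(i-1)},$$
and write $\kappa_s(x)$ for its value on the flag above. Choose a constant $\rho_0\in(0,1]$ with $\rho_0\kappa_0\le1$ on $U^+$, and define
$$\rho_{s+1}(x)=\min\{\rho_0,\ 2\rho_s(x),\ 1/\kappa_{s+1}(x)\}.\tag{7}$$
Call $(x,s)$ *sharp* if $\rho_s(x)\kappa_s(x)=1$. By (7),
$$\rho_s<\rho_0\ \text{ and }\ (x,s)\text{ not sharp}\quad\Longrightarrow\quad\rho_s=2\rho_{s-1}.\tag{8}$$
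Give $D$ the metric $|v|_s=|df^sv|/\rho_s$, with distance $d_s$ and balls $B_s$.

**Lemma 7.** *The following hold uniformly in $s$ and $D$.*

*(a) $\rho_s/C\le\rho_{s+1}\le2\rho_s$, and $\rho_s^{i-1}N_i(s)\le C_i$ for every $i\ge2$.*

*(b) $50d_s\le d_{s+1}\le Cd_s$. The functions $\log\rho_s$ and $\rho_s^{i-1}N_i(s)$ are uniformly Lipschitz for $d_s$. So is the logarithm of the density of Lebesgue measure on $D$ with respect to the volume of $|\cdot|_s$.*

*Proof.* For $i\le\ell_1$ the bound on $N_i$ holds by definition. Then (6) gives $\kappa_{s+1}\le C/\rho_s$, and hence the bounds on $\rho_{s+1}$. For $i>\ell_1$, induct on $i$. By (6), the numbers $n_s=\rho_s^{i-1}N_i(s)$ satisfy $n_{s+1}\le\frac12n_s+C$. This proves (a). The comparison of distances follows from (5).

In dilated coordinates, the coefficients defining $N_i$ at a nearby point are smooth functions of that point and of the derivatives of $\Phi$ there. Only derivatives of total order at most $i$, and of order at most $\ell$ in $b$, occur. By (a), $N_i(s)$ therefore has gradient at most $C_i\rho_s^{-i}$ along $f^sD$, almost everywhere.

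Wherever a term $N_i^{-1/(i-1)}$ realizes the minimum in (7), its gradient is thus bounded. The term $2\rho_s$ has gradient along $f^{s+1}D$ at most $1/50$ times that of $\rho_s$ along $f^sD$. By induction, $\rho_s$ has uniformly bounded gradient along $f^sD$. This gives the first two Lipschitz bounds.

Finally, the logarithmic Jacobian of $f$ on $f^mD$ has gradient at most $C(1+N_2(m))\le C/\rho_m$. For $m<s$ it is therefore $C50^{m-s}$-Lipschitz for $d_s$. Sum over $m$, and use the bound for $\log\rho_s$. ∎

Fix $r>0$ small. By Lemma 7, for $x\in U$ the flag over $B_s(x,10r)$, dilated by $1/\rho_s(x)$, is described by a single normal parametrization. All its derivatives are uniformly bounded. These dilated flags are therefore precompact in $C^\infty$. Lebesgue measure on the ball is comparable, after normalization, to Lebesgue measure in the parameter $a$.

We also take $r$ so small that $\rho_s\kappa_s\ge\frac12$ on $B_s(x,3r)$ whenever $(x,s)$ is sharp.

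### Equidistribution at this scale

On each $D$ choose $r$-separated, $r$-dense nets for $d_s$, $0\le s\le2S$. Greedy selection from a fixed countable dense set makes the choices measurable in $D$. Assign each point of $D$ to a nearest point of the last net. Assign each net point of level $s+1$ to a $d_s$-nearest net point of level $s$.

This defines nested partitions $\mathcal P_s$. Since $d_{s+1}\ge50d_s$, the atom $Q$ with centre $z$ satisfies
$$B_s(z,r/3)\subset Q\subset B_s(z,3r/2).$$
We only use atoms meeting $U$ and their descendants. These stay away from $\partial D$. By Lemma 7, each child has at least a fixed fraction $c_*>0$ of the Lebesgue measure of its parent.

**Lemma 8.** *(a) Fix $m$. Consider the distributions on $\mathcal P_{s+m}$ given by $\nu$ and by Lebesgue measure, both conditioned on $D$ and on the atom $\mathcal P_s(x)$. Their total variation distance tends to zero in probability.*

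*(b) Let $\mathcal G$ be a typical event. There are $\epsilon_j\to0$ such that, typically, every point of $B_s(x,10r)$ is within $d_s$-distance $\epsilon_j$ of a point $x'\in D$ belonging to a sample $(x',y',t',s)\in\mathcal G$.*

*Proof.* By Lemma 6(a), the conditional law of $x$ on $D$ has expected relative entropy $o(S)$ with respect to normalized Lebesgue measure. Let $e_s$ be the expected relative entropy of its restriction to $\mathcal P_s$. Then $e_s$ is nondecreasing and $0\le e_s\le o(S)$, so
$$\sum_{s=0}^S(e_{s+m}-e_s)=o(S).$$
By the chain rule, $e_{s+m}-e_s$ is the expected relative entropy of the two distributions in (a). Pinsker's inequality proves (a).

If $x$ lies in the child of $\mathcal P_i(x)$ containing the centre of $\mathcal P_i(x)$, then $B_{i+1}(x,10r)\subset\mathcal P_i(x)$. For Lebesgue measure, this happens at each level with conditional probability at least $c_*$. By (a), the inclusion
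$$B_s(x,10r)\subset Q:=\mathcal P_{s-m}(x)$$
fails with probability at most $(1-c_*)^m+o(1)$.

Again by (a), typically every atom of $\mathcal P_{s+m}$ in $Q$ has conditional $\nu$-probability at least $c_*^{2m}/2$. By Markov's inequality, the conditional probability of $\mathcal G^c$ given $(s,Q)$ is typically smaller than this. Each of these atoms then contains a suitable $x'$. Their $d_s$-diameters are at most $3r\,50^{-m}$. Let $m\to\infty$ sufficiently slowly. ∎

Let $E\subset U$ be the projection of $\operatorname{supp}\nu$ to the $x$ variable. For $x\in E$, call $(x,s)$ *full* if $\sqrt S\le s\le S-\sqrt S$ and every point of $B_s(x,10r)$ is within $d_s$-distance $\epsilon_j$ of $E\cap D$. For a suitable fixed sequence $\epsilon_j\to0$, fullness is typical.

## 5. The scale is bounded below

For a submanifold $A$ of the vector space $E^{\rm u}(z)$, define its conormal bundle by
$$\mathcal N(A)=\{a+\xi:\ a\in A,\ \xi\in E^{\rm s}(z),\ \omega(\xi,T_aA)=0\}.$$
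Define $\mathcal N(B)$ for $B\subset E^{\rm s}(z)$ symmetrically.

**Lemma 9.** *Consider full pairs $(x,s)$ with $j\to\infty$, $\rho_s(x)\to0$ and $f^sx\to z$. Let $(A,\Sigma)$ be a limit in $T_zX$ of the dilated flags over $B_s(x,10r)$. Then $A\subset E^{\rm u}(z)$, and $\Sigma$ has the same $\ell$-jet as $\mathcal N(A)$ at every point of $A$.*

*Proof.* The tangent planes of $f^sD$ approach $E^{\rm u}$ as $s\to\infty$. By continuity of $E^{\rm u}$, we get $A\subset E^{\rm u}(z)$.

Fix $v\in A$. By fullness, it is the limit of the dilated points $f^sx'$ for some $(x',y',t')\in\operatorname{supp}\nu$. Near $y'$, enlarge the vertical disc to a $d$-disc $W$ that has uniform smooth bounds and is uniformly transverse to $E^{\rm u}\oplus E^0$. Let $B'$, $W'$ and $L'$ be the images under $\varphi_{st_*-t'}$ of the vertical disc, $W$ and $L$. Then $B'\subset W'\cap L'$.

We have $t'-st_*\to\infty$. By the inclination lemma, the $\ell$-jet of $W'$ at the image of $y'$ stays bounded and its plane approaches $E^{\rm s}$. (Write the discs as graphs over $E^{\rm s}$. A long backward step contracts each derivative of the graph, up to terms involving lower derivatives.) After dilation, the jet of $W'$ therefore tends to that of $v+E^{\rm s}(z)$. By Lemma 6(b) and the bound $\rho_s\ge e^{-CT}$, the dilated jet of $L'$ tends to that of $\Sigma$ at $v$.

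Since $T_vA\cap E^{\rm s}(z)=0$, some $p$ of the equations defining $W'$ have uniformly independent differentials on $L'$. These equations cut out $B'$ in $L'$, so the dilated $\ell$-jets of $B'$ converge as well. Thus $\Sigma$ contains a $q$-manifold $B_v$ through $v$, transverse to $A$ in $\Sigma$, which lies in $v+E^{\rm s}(z)$ up to an error of order $\ell+1$ at $v$.

Let $\Phi$ be the normal parametrization of $(A,\Sigma)$, and let $\psi$ be a smooth function vanishing on $A+E^{\rm s}(z)$. Then $\psi\circ\Phi=O(|b|)$. Suppose $\psi\circ\Phi=O(|b|^i)$ with $i\le\ell$. Its term of degree $i$ at $v$ is a polynomial in $b$ alone, and this term vanishes on $T_vB_v$. By transversality it is zero. Induction gives $\psi\circ\Phi=O(|b|^{\ell+1})$.

After a change of order $|b|^{\ell+1}$ and a reparametrization, we may therefore write
$$\Phi(a,b)=\gamma(a)+\xi(a,b),\qquad\xi(a,b)\in E^{\rm s}(z),\quad\xi(a,0)=0,$$
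where $\gamma$ parametrizes $A$. The form $\omega$ vanishes on $f^sL$. In dilated coordinates, $\rho_s^{-2}\omega$ converges to the constant form $\omega_z$. Hence $\Phi^*\omega_z=O(|b|^\ell)$. Since $E^{\rm s}(z)$ is isotropic,
$$\partial_b\,\omega_z(\partial_a\gamma,\xi)=\omega_z(\partial_a\Phi,\partial_b\Phi)=O(|b|^\ell).$$
So $\omega_z(\partial_a\gamma,\xi)=O(|b|^{\ell+1})$, which is the assertion. ∎

**Lemma 10.** *Let $A$ be a limit disc as in Lemma 9, with graph parametrization $\gamma$, and put $\Theta=df^m(z)$. For every $\delta>0$ there are $C_\delta$ and $m_\delta$, independent of $A$ and $z$, such that for $m\ge m_\delta$ the flag $(\Theta A,\mathcal N(\Theta A))$ has $\kappa\le C_\delta25^{-m}$ outside a set of parameters of measure at most $\delta$.*

*Proof.* Put $\beta=\Theta\partial_1\gamma\wedge\dots\wedge\Theta\partial_p\gamma$. Then $|\beta|\ge1$ and $|D^i\beta|\le C_i\Gamma^{pm}$. Fix $N\ge\ell_1$ with $4^N>\Gamma^p$.

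Divide the parameter domain into cubes of side $4^{-m}$ and rescale each to unit size. On each cube, $\beta$ differs in $C^{\ell_1}$ by $O(4^{-m})$ from its Taylor polynomial $\beta_0$ of degree $N$. Also $\sup|\beta_0|\ge1$.

Polynomials of bounded degree satisfy $|\beta_0|\ge c_\delta\|\beta_0\|_{C^{\ell_1}}$ outside a fraction $c\delta$ of the cube. This follows from the Remez inequality, or from compactness of the unit sphere of polynomials. At the remaining points, for large $m$, the derivatives in the original parameter satisfy
$$|D^i(\beta/|\beta|)|\le C_\delta4^{mi}\qquad(i\le\ell_1).$$

On $\Theta A$, the parameter is the restriction of a linear map on $E^{\rm u}(f^mz)$ of norm at most $100^{-m}$. So the Gauss map of $\Theta A$ is the restriction of a map whose $i$th derivatives at these points are at most $C_\delta25^{-mi}$.

Shrink $\Theta A$ by the factor $25^{-m}$ and write it as a graph over its tangent plane at such a point. The Gauss map expresses the first derivative of the graph as a function of the point on the graph. Differentiating this relation bounds the derivatives through order $\ell_1+1$ by a constant depending on $\delta$. The conormal construction commutes with dilations, and the bound on $\kappa$ follows. ∎

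**Lemma 11.** $\displaystyle\lim_{\rho\to0}\limsup_{j\to\infty}\mathbb P(\rho_s(x)<\rho)=0.$

*Proof.* Fix $\delta>0$. We claim that there are $m$ and $\rho_*>0$ such that, for large $j$, the following holds. If $(x,s)$ is full and $\rho_s(x)\le\rho_*$, then
$$\{x'\in\mathcal P_s(x):\ \rho_{s+m}(x')\kappa_{s+m}(x')\ge\tfrac12\}\tag{9}$$
has relative Lebesgue measure at most $\delta$ in $\mathcal P_s(x)$.

Fix $m$ large in terms of $\delta$. If no $\rho_*$ works, take counterexamples with $j\to\infty$ and $\rho_s(x)\to0$, and apply Lemma 9. The dilated maps $f^m$ converge smoothly to $\Theta=df^m(z)$, and $\Theta\mathcal N(A)=\mathcal N(\Theta A)$. So $\rho_s(x)\kappa_{s+m}$ converges uniformly to the function $\kappa$ of Lemma 10. On the atom we have $\rho_{s+m}\le C2^m\rho_s(x)$. Outside a fraction $\delta$ of the atom it follows that
$$\rho_{s+m}\kappa_{s+m}\le C_\delta'(2/25)^m+o(1)<\tfrac12 .$$
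This contradiction proves the claim.

An atom of $\mathcal P_{s+m}$ in $\mathcal P_s(x)$ which contains a point sharp at time $s+m$ lies in the set (9). Lemma 8(a) therefore gives
$$\mathbb P\big((x,s+m)\text{ is sharp},\ \rho_s\le\rho_*\big)\le\delta+o(1).$$
Since $\rho_s\le C^m\rho_{s+m}$, shifting $s$ gives a number $\rho\in(0,\rho_0)$ with
$$\mathbb P\big((x,s)\text{ is sharp},\ \rho_s<\rho\big)\le\delta+o(1).$$

Put $v_s=\max\{0,\log(\rho/\rho_s)\}$, so that $v_0=0\le v_S$. If $v_s=0$, then $v_s-v_{s-1}\le0$. If $v_s>0$, this increment is at most $C$ at sharp times, and it equals $-\log2$ at other times by (8). Summing the increments gives
$$\#\{s\le S:\rho_s<\rho\}\le C\,\#\{s\le S:\rho_s<\rho,\ (x,s)\text{ sharp}\},$$
with $C$ independent of $\delta$. Hence $\mathbb P(\rho_s<\rho)\le C\delta+o(1)$. ∎

Everything in §4 and Lemmas 9–11 applies equally to $y$, the vertical discs and $f^{-1}$. We use the same $\rho_0$ on both sides. Let $\rho_s'(y)$ be the resulting scale after $S-s$ backward steps. It is attached to the point $f^{s-S}y$. The bounded-time map $\varphi_{St_*-t}$ takes this point to $\varphi_{st_*-t}y$, where Lemma 6(b) compares the two sides. Call a sample *doubly full* if it is full on both sides. This is typical.

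**Lemma 12.** *There is $\rho_*>0$ such that typically $\min(\rho_s,\rho_s')>\rho_*$.*

*Proof.* **Step 1.** There is $\rho_*\in(0,\rho_0)$ such that, for large $j$, no doubly full sample has $(x,s)$ sharp and $\rho_s\le\min(\rho_*,\rho_s')$.

Otherwise take such samples with $\rho_s\to0$ and dilate by $1/\rho_s$. By Lemma 9, the limit flag is $(A,\mathcal N(A))$. By sharpness, it has $\kappa=1$ at the origin.

The $\ell$-jet of $\mathcal N(A)$ at the origin is also that of $\mathcal N(B)$ for some $q$-manifold $B\subset E^{\rm s}(z)$. If $\rho_s'/\rho_s$ stays bounded, this follows from the backward version of Lemma 9 and Lemma 6(b). If $\rho_s'/\rho_s\to\infty$, the limit jet is flat, and we take $B$ linear.

A point $v\in A\subset E^{\rm u}(z)$ is thus within $O(|v|^{\ell+1})$ of a point $b+\xi\in\mathcal N(B)$. Taking stable components gives $b=O(|v|^{\ell+1})$. Hence $v$ is within $O(|v|^{\ell+1})$ of the annihilator of $T_0B$ in $E^{\rm u}(z)$, which is a $p$-plane. So the graph function $G$ of $A$ over $T_0A$ has vanishing derivatives at $0$ through order $\ell$.

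Suppose that $D^iG(0)$ is its first nonzero derivative, so $i>\ell$. Fix $m$. The discs at time $s-m$, dilated by $1/\rho_s$, converge near the origin to $df^{-m}(z)A$. Since $\rho_{s-m}\ge2^{-m}\rho_s$, Lemma 7 bounds the $i$th derivative of this graph by $C_i2^{mi}$. The first nonzero derivative transforms as a tensor under linear maps. Therefore
$$|D^iG(0)|\le C_i\,2^{mi}\,\Gamma^m100^{-mi}=C_i(\Gamma/50^i)^m.$$
Letting $m\to\infty$ gives a contradiction. Thus $A$ is flat to infinite order at the origin, and so is $\mathcal N(A)$. This contradicts $\kappa=1$ and proves Step 1.

Decrease $\rho_*$ so that the symmetric statement also holds.

**Step 2.** Put $\underline\rho_s=\min(\rho_s,\rho_s')$. Suppose the sample is doubly full and $\underline\rho_s\le\rho_*$. If $\rho_s\le\rho_s'$, then Step 1 and (8) give $\underline\rho_{s-1}\le\underline\rho_s/2$. Otherwise $\underline\rho_{s+1}\le\underline\rho_s/2$.

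For fixed $m$, typically all times in $[s-m,s+m]$ are doubly full. We can then repeat this step $m$ times. The direction cannot reverse, because $\underline\rho$ strictly decreases. So one of $\underline\rho_{s\pm m}$ is at most $2^{-m}\rho_*$, and
$$\mathbb P(\underline\rho_s\le\rho_*)\le2\,\mathbb P(\underline\rho_s\le2^{-m}\rho_*)+o(1).$$
Let $j\to\infty$ and then $m\to\infty$, using Lemma 11 on both sides. ∎

### End of the proof of Theorem 2

Let $J_s(x)$ be the $\ell$-jet of $f^sL$ at $f^sx$. By Lemma 12 it typically lies in a fixed compact set. Along a subsequence, its law converges to a compactly supported probability measure. This measure is $f$-invariant because $s$ is uniform and $S\to\infty$. Let $\mathcal K_0$ be its support, and put
$$\mathcal K=\bigcup_{0\le\tau\le t_*}\varphi_\tau\mathcal K_0.$$
This set is nonempty, compact and flow-invariant.

Typically $J_s(x)$ is within $o(1)$ of $\mathcal K_0$. By Lemma 6(b), the jet of $f^{s-S}L$ at $f^{s-S}y$ is then within $o(1)$ of $\mathcal K$. Apply Lemma 8(b) to this event on both sides.

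Let $J\in\mathcal K_0$. Every neighbourhood of $J$ has positive limiting probability. So we can choose samples with $J_s(x)\to J$ for which both density conclusions and the conclusion of Lemma 12 hold.

The scales of these samples are at least $\rho_*$. Along a subsequence, the undilated flags therefore converge smoothly on discs of uniform size. The forward limit disc is tangent to $E^{\rm u}$, so it lies in an unstable leaf. The jets along it lie in $\mathcal K$, by density and continuity. It is thus a $p$-dimensional $\mathcal K$-disc at $J$.

In the same way, the backward limit is a $q$-dimensional stable $\mathcal K$-disc at a bounded-time translate of $J$. Flowing for bounded times gives both discs at every element of $\mathcal K$, with uniform bounds. This contradicts Proposition 5 and proves Theorem 2. ∎

## 6. Eigenfunction averages

We use the following case of the geodesic beam estimate [CG2, Theorem 11 and Proposition 3.3], restated in [CG3, Theorem 5].

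Let $R=h^{1/4}$ and fix a small $\tau\in(0,1]$. Fix a hypersurface of $T^*M$ which contains $SN^*H$ and is transverse to the homogeneous geodesic flow. The *tube* with centre $x\in SN^*H$ is the flow-out, for times $|t|\le\tau+R$, of the $R$-ball about $x$ in this hypersurface.

**Theorem (Canzani–Galkowski).** *There are $c_0>0$ and a cover of $SN^*H$ by tubes, whose centres form boundedly many $R$-separated families, with the following property. Divide the centres into classes $\mathcal B,\mathcal G_1,\mathcal G_2,\dots$. Suppose $0<t_i<T\le c_0\log h^{-1}$, and that the union of the tubes of $\mathcal G_i$ is disjoint from its image under $\varphi_t$ for all $t\in[t_i,T]$. Then, for small $h$,*
$$\begin{aligned}h^{\frac{k-1}2}\Big|\int_Hwu\,d\sigma_H\Big|\le{}&C\|w\|_\infty R^{\frac d2}\Big[|\mathcal B|^{\frac12}\|u\|_{L^2}+\sum_i(|\mathcal G_i|t_i)^{\frac12}\Big(\frac{\|u\|_{L^2}}{\sqrt T}+\frac{\sqrt T}h\|Pu\|_{L^2}\Big)\Big]\\&+C\|w\|_\infty h^{-1}\|Pu\|_{H_h^{(k-3)/2}}+C_wh\big(\|u\|_{L^2}+\|Pu\|_{H_h^{(k-3)/2}}\big).\end{aligned}$$
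*The constants are uniform under small smooth perturbations of $H$, and for $w$ in bounded subsets of $C^\infty$.*

### Proof of (1)

Cover $L=SN^*H$ by finitely many sets $U$ from Theorem 2, with $Z_0=U$. Assign each centre to one set $U$ containing it. Put $T=c_1\log h^{-1}$, with $c_1$ small.

For a centre $x$ assigned to $U$, let $m(x)$ be the largest integer $m\le T+3$ with $x\in Z_m$. Let $\mathcal G_{U,m}$ consist of the centres assigned to $U$ with $m(x)=m$. For small $c_1$ we have $R\le e^{-K(T+3)}$. The covering bound and the separation of the centres then give
$$R^d|\mathcal G_{U,m}|\le Ce^{-cm}.\tag{10}$$

Suppose $x,y\in\mathcal G_{U,m}$ and $t\in[m+4,T]$. If the image under $\varphi_t$ of the tube about $x$ meets the tube about $y$, then for some $t'$ with $|t'-t|\le3$,
$$\operatorname{dist}(\varphi_{t'}x,y)\le Ce^{CT}R<e^{-K(T+3)},$$
again because $c_1$ is small. By Theorem 2, $x$ or $y$ lies in $Z_{\lfloor t'\rfloor}$. This is impossible, since $m<\lfloor t'\rfloor\le T+3$.

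We may therefore use the classes $\mathcal G_{U,m}$ with $t_i=m+4<T$, and put the remaining centres in $\mathcal B$. By (10),
$$R^{d/2}\sum_i(|\mathcal G_i|t_i)^{1/2}\le C,\qquad R^{d/2}|\mathcal B|^{1/2}\le Ce^{-cT/2}.$$
This proves (1) for $u_0=\mathbf 1_{[0,2]}(-h^2\Delta)u$, since $\|Pu_0\|_{L^2}\le C\|Pu\|_{H_h^{(k-3)/2}}$. For $u_1=u-u_0$, the trace theorem and the spectral theorem give
$$\|u_1\|_{L^2(H)}\le Ch^{-k/2}\|u_1\|_{H_h^{(k+1)/2}}\le Ch^{-k/2}\|Pu\|_{H_h^{(k-3)/2}}.$$
This contribution is also bounded by the right side of (1). ∎

### Proof of (2)

Only the normal derivative remains. In Fermi coordinates $(x',x_n)$ put
$$I(x_n)=\int_Hw(x')\phi_h(x',x_n)\,d\sigma_H(x').$$
The traces of $\phi_h$ and $h\partial_{x_n}\phi_h$ on parallel hypersurfaces are $O(h^{-1/2})$ in $L^2$. Use the eigenfunction equation and integrate the tangential derivatives by parts. This gives $h^2I''+I=O(h^{1/2})$, and hence
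$$hI'(0)=I(\pi h/2)+O(h^{1/2}).$$

Now $I(\pi h/2)$ is an average, with a uniformly smooth weight, over a hypersurface that is $O(h)$-close to $H$ in $C^\infty$. Classify its tube centres by their nearest points in $SN^*H$. Since $h\ll R$, the proof of (1) applies unchanged and gives $I(\pi h/2)=O((\log h^{-1})^{-1/2})$. ∎

### Proof of Corollary 3

For each set $U$ in the finite cover, the covering bound shows that $\limsup_mZ_m$ has Hausdorff dimension at most $\max\{0,d-c/K\}$. Let $Z$ be the union of these sets.

The set $V=U\setminus\bigcup_{m\ge m_0}Z_m$ satisfies $\varphi_tV\cap V=\emptyset$ for all $t\ge m_0$. By Poincaré recurrence, its flow-out over a bounded time interval is null for every invariant probability measure. Thus $\mu_H(V)=0$. Countably many such sets cover $SN^*H\setminus Z$. ∎
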